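\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Failure of compactness with $d$ entropies]{Failure of compactness and of strong traces for $d$-dimensional scalar conservation laws with $d$ entropies}
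\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $d\geq 2$ and the smooth flux $f$ is non-degenerate, then for any $d$ smooth entropies the equation
$$
\pa_t u+\dv_x f(u)=0,\qquad x\in\R^d,
$$
has a bounded periodic weak solution which conserves all of these entropies and has no strong trace at $t=0$. A weak limit of such solutions need not be a solution. Hence the one-dimensional compensated compactness theorem, in which the single entropy $f$ suffices, extends to $d$ dimensions neither with the entropies $f_1,\dots,f_d$ nor with any other $d$ smooth entropies. In particular, the time regularity assumption cannot be removed from the two-dimensional theorem of Tadmor, Rascle and Bagnerini, and the three-dimensional analogue of that theorem is false.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to decide whether $d$ entropies can prevent oscillations in the scalar conservation law
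\begin{equation}\label{law}
\pa_t u+\dv_x f(u)=0,\qquad (t,x)\in\R\times\R^d .
\end{equation}
We study bounded weak solutions of \eqref{law} which also satisfy
\begin{equation}\label{ent}
\pa_t\eta_i(u)+\dv_x q_i(u)=0,\qquad q_i'=\eta_i'f',\qquad i=1,\dots,d.
\end{equation}
The following hypotheses are in force throughout the paper:
\begin{itemize}
\item $d\geq2$, and $I\subset\R$ is an open interval;
\item $f\in C^\infty(I;\R^d)$ and $\eta_1,\dots,\eta_d\in C^\infty(I)$;
\item the flux is non-degenerate: if $(\xi_0,\xi')\in\R\times\R^d$ is nonzero, then $\xi_0+\xi'\cdot f'$ does not vanish identically on any subinterval of $I$.
\end{itemize}

We shall show (Theorem \ref{main}) that, however the entropies are chosen, there is a solution of the following kind.

\begin{definition}\label{osc}
Let $u$ be a measurable $\Z^{d+1}$-periodic function with values in a compact subset of $I$, satisfying \eqref{law} and \eqref{ent} in $\mathcal D'(\R^{d+1})$. We call $u$ an \emph{oscillating solution} if there are constants $\bar u\in I$, $\sigma>0$ and a set $E\subset(0,\infty)$ of full measure such that $u(t,\cdot)\rightharpoonup\bar u$ weakly-$\star$ as $t\to0$, $t\in E$, while
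$$
\int_{(0,1)^d}|u(t,x)-\bar u|\,dx\geq\sigma\qquad\text{for all }t\in E.
$$
\end{definition}

An oscillating solution has no strong trace at $t=0$ and does not decay to its mean. Its rescalings $u(jt,jx)$, $j=1,2,\dots$, solve \eqref{law}, \eqref{ent} and have no strongly convergent subsequence.

The question goes back to the compensated compactness method of Tartar \cite{Tar}. Let $d=1$ and let $(u_j)$ be bounded in $L^\infty$. Suppose that the left-hand side of \eqref{law} and the production of the single entropy $\eta=f$ are precompact in $H^{-1}_{\rm loc}$. Then $f$ commutes with weak limits of $(u_j)$, and $(u_j)$ is precompact in $L^1_{\rm loc}$ if $f$ is non-degenerate; see \cite{Tar} for convex fluxes and \cite{CL,TRB} in general. For convex fluxes, one entropy is enough for uniqueness as well \cite{Pan94,DOW,CC}. In several dimensions, the compactness theorems of \cite{LPT,Pan10} and the strong trace theorems of \cite{Vas,Pan05} use an infinite family of entropies.

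The work closest to ours is that of Tadmor, Rascle and Bagnerini \cite{TRB}; see also \cite{KRT}. They proved that for $d=2$ the two entropies $f_1,f_2$ give compactness, provided that one has in addition a uniform bound on $\pa_tu_j$. As far as we know, it has remained open whether this bound is needed, and whether $f_1,\dots,f_d$ can play the same role for $d\geq3$.

The number $d$ is the natural one. With fewer entropies, the jump conditions are at most $d$ linear equations for a normal in $\R^{d+1}$. Any two states can then be joined by a discontinuity which produces none of the entropies, and compactness fails trivially. For $\eta_i=f_i$, on the other hand, \eqref{law} and \eqref{ent} say that the square matrix
$$
\int^u a(v)\otimes a(v)\,dv,\qquad a=(1,f'),
$$
is divergence-free. This is the tensor to which compensated integrability is applied in \cite{SS}. Its increments are positive definite, so no two states can be joined, and for $d=1$ the div-curl lemma turns this positivity into compactness. Garroni and Nesi \cite{GN} showed that approximately divergence-free fields can oscillate among three pairwise incompatible $3\times3$ matrices. Those matrices, however, are freely chosen and are not ordered, whereas here the curve of matrices is prescribed and increasing.

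We construct a self-similar measure with infinitely many atoms which is a laminate for the multidimensional Burgers flux. A blow-up in the state variable transfers it to arbitrary fluxes and entropies. Laminates of infinite order are familiar from \cite{Far}, and the passage from an open set of laminates to exact solutions follows \cite{MS,Kir,DS}. We obtain the required openness from an accessibility argument of Krener \cite{Kre}.

The remaining sections are arranged in the following way.

In Section 2 we rewrite \eqref{law}, \eqref{ent} as a differential inclusion, recall the convex integration scheme, and introduce the scaling.

In Section 3 we treat the polynomial model which arises in the scaling limit.

In Section 4 we pass to general fluxes and entropies and prove the main theorem.

In Section 5 we draw the consequences for compensated compactness.

\section{Auxiliary results}

Put $n=d+1\geq3$ and $y=(t,x)\in\R^n$. Indices of vectors and matrices run from $0$ to $d$, and $\Div$ denotes the row-wise divergence in $y$. We begin with a classical fact about Wronskians.

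\begin{lemma}\label{wr}
Let $g$ be a smooth, nowhere vanishing, vector-valued function on an interval. There are a subinterval, an integer $k$ and a fixed subspace of which $g(v),g'(v),\dots,g^{(k-1)}(v)$ is a basis for every $v$ in the subinterval.
\end{lemma}

\begin{proof}
Take the largest $k$ for which these vectors are independent at some point, and an interval on which they stay independent. There $g^{(k)}$ is a combination of them with smooth coefficients. If $\xi$ is orthogonal to them at one point, then $\xi\cdot g$ solves a linear differential equation with zero data, and so vanishes on the interval.
\end{proof}

Apply the lemma to $a=(1,f')$. By non-degeneracy, $k=n$. On the resulting interval, apply it to $(1,\eta_1',\dots,\eta_d')$. The components of this vector then span a space of functions with a basis $b_0=1,b_1,\dots,b_{k-1}$ whose Wronskian does not vanish. If $k<n$, fix a point $c$ and add the functions $b_j=(v-c)^j$, $k\leq j<n$. The Wronskian of $b=(b_0,\dots,b_d)$ is nonzero near $c$. Finally, apply the lemma there to $b\otimes a$, and shrink the interval once more.

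We obtain a bounded open interval $J$ with $\bar J\subset I$, a point $c_0\in J$ and a subspace $\V\subset\R^{n\times n}$ such that the curve
$$
M(v)=\int_{c_0}^v b(s)\otimes a(s)\,ds,\qquad v\in\bar J,
$$
has the following properties.
\begin{itemize}
\item[(H1)] The matrices $W_a(v)$ and $W_b(v)$ with columns $a^{(j)}(v)/j!$ and $b^{(j)}(v)/j!$, $0\leq j\leq d$, are invertible on $\bar J$.
\item[(H2)] $K:=M(\bar J)\subset\V$, and $M'(v),M''(v),\dots$ span $\V$ for every $v\in\bar J$.
\item[(H3)] For some $i$, the function $M_{i0}''=b_i'$ has no zero in $\bar J$.
\end{itemize}
Note that $M_{00}(v)=v-c_0$. If $u$ takes values in $\bar J$ and $\Div M(u)=0$, then \eqref{law} and \eqref{ent} hold.

We call $z\in J$ a \emph{root} of a matrix $Y$ if it is a simple zero of $v\mapsto\det(M(v)-Y)$. A root extends to a smooth function $z(\cdot)$ near $Y$, with differential
\begin{equation}\label{dz}
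dz(C)=\frac{\cof(M(z)-Y):C}{\cof(M(z)-Y):M'(z)} .
\end{equation}
In particular,
\begin{equation}\label{dz1}
dz(M'(z))=1,\qquad dz(M(z)-Y)=0 .
\end{equation}

A segment $[X,X']$ is \emph{singular} if $\det(X-X')=0$. Divergence-free fields can oscillate along such segments. The potential used to localize the oscillation is of the kind constructed in \cite{Rai}.

\begin{lemma}\label{wave}
Let $C\in\V$ with $\det C=0$, let $\lambda,\delta\in(0,1)$, and let $\Omega\subset\R^n$ be bounded and open. There is $\varphi\in C_c^\infty(\Omega;\V)$ with $\Div\varphi=0$ and $\int\varphi=0$, whose values lie within $\delta$ of $[-\lambda C,(1-\lambda)C]$. It equals $(1-\lambda)C$ and $-\lambda C$ on open sets of measure at least $(1-\delta)\lambda|\Omega|$ and $(1-\delta)(1-\lambda)|\Omega|$, respectively.
\end{lemma}

\begin{proof}
For $\xi\neq0$ the map $\mathcal A(\xi):\V\to\R^n$, $Y\mapsto Y\xi$, is onto. Indeed, if $P$ is orthogonal to its range, then $(P\cdot b)(\xi\cdot a)=0$ on $J$, and $P=0$ by (H1). Put
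$$
\gamma(\xi)=\det(\mathcal A\mathcal A^*),\qquad
\mathcal B(\xi)=\gamma(\xi)\,{\rm Id}-\mathcal A^*\adj(\mathcal A\mathcal A^*)\mathcal A .
$$
Then $\mathcal B$ is a homogeneous polynomial of degree $2n$, $\mathcal A\mathcal B=0$, and $\gamma(\xi)>0$ for $\xi\neq0$. Choose $\xi\ne0$ with $C\xi=0$, so that $\mathcal B(\xi)C=\gamma(\xi)C$.

Let $h$ be a smooth periodic function of mean zero with values in $[-\lambda,1-\lambda]$, equal to $1-\lambda$ and $-\lambda$ on intervals which fill almost the fractions $\lambda$ and $1-\lambda$ of a period. Let $S$ be periodic with $S^{(2n)}=h$. Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on an open set of almost full measure. The field
$$
\varphi=\gamma(\xi)^{-1}j^{-2n}\,\mathcal B(\nabla)\big[\chi(y)S(j\xi\cdot y)C\big]
$$
is divergence-free and has mean zero. It equals $\chi\,h(j\xi\cdot y)C+O(1/j)$, with no error on the open set where $\chi=1$. It remains to take $j$ large.
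\end{proof}

Let $U\subset\V$. A \emph{laminate in $U$} with barycenter $Y\in U$ is a measure obtained from $\delta_Y$ by finitely many splittings. A splitting replaces a term $m\delta_X$ by $m\lambda\delta_{X'}+m(1-\lambda)\delta_{X''}$, where $[X',X'']\subset U$ is singular, $0<\lambda<1$, and $X=\lambda X'+(1-\lambda)X''$. Set
$$
\Theta_U(Y)=\inf\Big\{\int\dist(\cdot,K)\,d\pi:\ \pi\text{ is a laminate in $U$ with barycenter }Y\Big\}.
$$
Then $\Theta_U\leq\dist(\cdot,K)$, and $\Theta_U$ is convex on every singular segment contained in $U$. The next statement is the Baire category method of \cite{Kir,DS}.

\begin{proposition}\label{baire}
Let $U$ be bounded and open in $\V$, with $\Theta_U\equiv0$. Let $\bar Y\in U$ and $\Omega=(0,1)^n$. Denote by $\X_0$ the set of fields $\bar Y+\varphi$ with values in $U$, where $\varphi\in C_c^\infty(\Omega;\V)$ and $\Div\varphi=0$. Let $\X$ be the weak closure of $\X_0$ in $L^2$. Then the elements of $\X$ which take values in $K$ a.e.\ are weakly dense in $\X$.
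\end{proposition}

\begin{proof}
Let $Y\in\X_0$, $\delta>0$ and $y\in\Omega$. Take a laminate $\pi$ in $U$ with barycenter $Y(y)$ and $\int\dist(\cdot,K)\,d\pi<\delta$. Apply Lemma \ref{wave} once for each splitting, on the open set where the current field equals the matrix being split. This gives a divergence-free $\varphi_y\in C_c^\infty(\Omega;\V)$ of mean zero, such that $Y(y)+\varphi_y$ takes values in a compact subset of $U$ and has mean distance less than $2\delta$ from $K$.

On any sufficiently small cube centered at $y$, the sum of $Y$ and the rescaled copy of $\varphi_y$ takes values in $U$ and has mean distance less than $3\delta$ from $K$. By Vitali's theorem, finitely many disjoint cubes of this kind, as small as we wish, cover $\Omega$ up to an arbitrarily small measure. Since the perturbations are uniformly bounded and have mean zero on each cube, their sum is weakly small. Hence every $Y\in\X$ is a weak limit of fields $Y_j\in\X_0$ with $\int_\Omega\dist(Y_j,K)\to0$.

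The space $\X$ is compact and metrizable. The identity from $\X$ to $L^2$ with the norm topology is a pointwise limit of continuous maps, namely of mollifications. Its points of continuity are therefore dense. At such a point $Y$ the convergence $Y_j\to Y$ is strong, and so $Y\in K$ a.e.
\end{proof}

\subsection{Scaling}
Denote
$$
e(v)=(1,v,\dots,v^{d}),\qquad H(v)=\int_0^ve\otimes e,\qquad \Delta_\ell=\diag(1,\ell,\dots,\ell^{d}).
$$
For $c\in J$, small $\ell>0$ and $v$ in a bounded interval, put
$$
a_{c,\ell}(v)=\Delta_\ell^{-1}W_a(c)^{-1}a(c+\ell v),
$$
define $b_{c,\ell}$ in the same way, and let $M_{c,\ell}(v)=\int_0^vb_{c,\ell}\otimes a_{c,\ell}$. By Taylor's formula, $a(c+\ell v)-W_a(c)\Delta_\ell e(v)$ is $\ell^n$ times a smooth function. Thus $a_{c,\ell}$, $b_{c,\ell}$ and $M_{c,\ell}$ are smooth in $(c,\ell,v)$ up to $\ell=0$, and
$$
a_{c,0}=b_{c,0}=e,\qquad M_{c,0}=H.
$$
We have $M_{c,\ell}(v)=\Lambda_{c,\ell}(M(c+\ell v))$, where
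$$
\Lambda_{c,\ell}(Y)=\ell^{-1}\Delta_\ell^{-1}W_b(c)^{-1}\big(Y-M(c)\big)W_a(c)^{-T}\Delta_\ell^{-1}.
$$
This is an affine bijection of $\R^{n\times n}$ which preserves singular segments.

For fixed $h\in\R$ and $\theta>0$, two such normalizations are related by
$$
T^h_{c,\ell}(Y):=\Lambda_{c,\ell}\circ\Lambda_{c+h\ell,\theta\ell}^{-1}(Y)=M_{c,\ell}(h)+\theta\,S_bYS_a^T .
$$
Here $S_a$ has the columns $\theta^ja_{c,\ell}^{(j)}(h)/j!$, and similarly for $S_b$. Hence $T^h_{c,\ell}$ is also smooth up to $\ell=0$. The map $T^h_{c,0}$ does not depend on $c$, and letting $\ell\to0$ in $T^h_{c,\ell}(M_{c+h\ell,\theta\ell}(v))=M_{c,\ell}(h+\theta v)$ gives
\begin{equation}\label{T0}
T^h_{c,0}(H(v))=H(h+\theta v).
\end{equation}

\section{A self-similar laminate in the polynomial case}

Here we work with the curve $H$. It corresponds to the Burgers flux $f_i(u)=u^{i+1}/(i+1)$ with the entropies $\eta_i=f_i$. For a probability measure $\mu$ on $\R$ with finite moments, write $H(\mu)=\int H\,d\mu$. We identify $P\in\R^n$ with the polynomial $P\cdot e(v)$, so that $P^TH(v)Q=\int_0^vPQ$.

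\begin{theorem}\label{model}
Let $n\geq3$. There are $\eps,\theta\in(0,1)$, $D>0$ and a compactly supported probability measure $\nu$ such that
\begin{equation}\label{self}
\nu=\frac{1-\eps}{2}(\delta_1+\delta_{-1})+\frac\eps2(\nu_++\nu_-),
\end{equation}
where $\nu_\pm$ is the image of $\nu$ under $v\mapsto\pm D+\theta v$, and the following holds.
\begin{itemize}
\item[(i)] The number $\mp1$ is a simple zero of $z\mapsto\det(H(z)-H(\nu_\pm))$.
\item[(ii)] The number $\eps$ is a simple zero of $s\mapsto\det(X^-(s)-X^+(s))$, where
$$
X^\pm(s)=(1-s)H(\mp1)+sH(\nu_\pm).
$$
\end{itemize}
\end{theorem}

Thus $H(\nu)$ is the midpoint of the singular segment $[X^-(\eps),X^+(\eps)]$. Each endpoint splits, again along a singular segment, into a point of the curve and a smaller copy of $H(\nu)$. The atom on the right is paired with the copy on the left, and this is what allows $X^--X^+$ to be singular although $H$ is increasing.

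For the simplicity of the zeros in (i) we use the following lemma.

\begin{lemma}\label{roots}
Let $\mu$ be a compactly supported probability measure which is not a Dirac mass. Then $z\mapsto\det(H(z)-H(\mu))$ has exactly $n$ real zeros, and they are simple. At each of them, the kernel is spanned by a polynomial $P$ with $P(z)=1$.
\end{lemma}

\begin{proof}
We have $H(z)-H(\mu)=\int e\otimes e\;\omega\,dv$ with $\omega(v)=\mathbf 1_{\{v<z\}}-\mu((v,\infty))$. The function $(z-v)\omega(v)$ is nonnegative and not a.e.\ zero. If $P=(z-v)Q$ lies in the kernel, pairing it with $Q$ gives $\int(z-v)Q^2\omega\,dv=0$, so $Q=0$. Hence a nontrivial kernel is spanned by one $P$ with $P(z)=1$.

Since $P^TH'(z)P=1$, the corresponding eigenvalue crosses zero with positive speed. The symmetric matrix $H(z)-H(\mu)$ is negative definite to the left of the support of $\mu$ and positive definite to the right of it. So there are exactly $n$ crossings.
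\end{proof}

\noindent{\bf Proof of Theorem \ref{model}:}

\smallskip
\noindent\emph{Step 1.} For $\tau>0$, $D\geq1/2$ and $0<\theta\leq1$, put $r=\tau/D$ and $\eps=r/(1+r)$. Let $s_0,s_1,\dots$ be independent fair signs. Let $N$ be independent of them, with $\mathbb P(N=k)=(1-\eps)\eps^k$ for $k\geq0$. Define $\nu$ as the law of
$$
D\sum_{j<N}\theta^js_j+\theta^Ns_N .
$$
Distinguishing $N=0$ from $N\geq1$ gives \eqref{self}. The measure $\nu$ is even, and its moments are finite and continuous in $(\tau,D,\theta)$. Its support is compact if $\theta<1$. Set
$$
A=H(1)-H(\nu_-),\qquad B=B_0-rB_1,
$$
where $B_0=H(1)-H(-1)$ and $B_1=H(\nu_+)-H(\nu_-)$ are positive definite. Let $\alpha$ be the smallest eigenvalue of $A$, and $\beta$ the largest eigenvalue of $B$. It is enough to find parameters with
\begin{equation}\label{goal}
\theta<1,\qquad\alpha=\beta=0,\qquad\dim\ker B=1 .
\end{equation}
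Indeed, (i) then follows from Lemma \ref{roots} and the reflection $v\mapsto-v$. Moreover, $X^-(s)-X^+(s)=(1-s)B_0-sB_1$, and (ii) follows by diagonalizing the forms $B_0$ and $B_1$ simultaneously.

\smallskip
\noindent\emph{Step 2.} In this step $\theta=1$. Then $\nu$ is the law of $DW+s_N$, where $W=\sum_{j<N}s_j$ is independent of $s_N$. By \eqref{self}, the moments $m_k$ of $\nu$ satisfy
\begin{equation}\label{mom}
\begin{gathered}
m_2=1+rD^2,\qquad m_4=1+r(D^4+6D^2m_2),\\
m_6=1+r(D^6+15D^4m_2+15D^2m_4).
\end{gathered}
\end{equation}
For a polynomial $P$ of degree less than $n$, put $G(v)=\int_0^vP(s-D)^2ds$. Then
\begin{align}
P^TAP&=G(1+D)-\int G\,d\nu,\label{fA}\\
\tfrac12P^TBP&=\frac12\int_{-1}^1P^2-\tau\int\frac1{2D}\int_{-D}^DP(v+s)^2\,ds\,d\nu(v).\label{fB}
\end{align}
We record four facts about the signs of $\alpha$ and $\beta$.

\smallskip
(a) \emph{If $\tau<1$, then $\beta>0$.} Take $P=1$ in \eqref{fB}.

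\smallskip
(b) \emph{There is $\tau_1>2$ such that $\beta<0$ for $\tau=\tau_1$ and all $D\geq1/2$.} We have
$$
\mathbb P(W=0)=(1-\eps)\sum_{k\ge0}\binom{2k}{k}\Big(\frac\eps2\Big)^{2k}=(1+2r)^{-1/2},
$$
so $\nu(\{1\})\geq\frac12(1+4\tau)^{-1/2}$. Since $[-1,1]\subset[1-4D,1+4D]$, the equivalence of norms on polynomials gives a constant $\kappa_n>0$ with
$$
\frac1{2D}\int_{-D}^DP(1+s)^2ds\geq\frac{\kappa_n}2\int_{-1}^1P^2 .
$$
By \eqref{fB}, any $\tau_1>2$ with $\kappa_n\tau_1>2(1+4\tau_1)^{1/2}$ will do.

\smallskip
(c) \emph{There is $D_1>2$ such that $\alpha>0$ for $D=D_1$ and all $\tau\leq\tau_1$.} By an affine change of the variable $v$, the matrix $A$ is congruent to $H(1+1/D)-H(\tilde\nu)$, where $\tilde\nu$ is the law of $W+s_N/D$. As $D\to\infty$ we have $\eps\leq\tau_1/D\to0$. Hence this matrix tends to the positive definite matrix $H(1)$, uniformly in $\tau\leq\tau_1$.

\smallskip
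(d) \emph{Put $D_0=1/2$ if $n=3$, and $D_0=2$ if $n\geq4$. There is $\tau_0\in(1/2,2)$ such that, for $D=D_0$, we have $\beta>0$ if $\tau\leq\tau_0$ and $\alpha<0$ if $\tau\geq\tau_0$.}

Let $n=3$ and $D=1/2$. Then $m_2=1+\frac14r$ and $m_4=1+\frac{25}{16}r+\frac38r^2$. Choose $P$ with $P(v-D)=v^2+v-1$, so that $G=\frac15v^5+\frac12v^4-\frac13v^3-v^2+v$. By \eqref{fA},
$$
P^TAP=\frac{87}{40}-\frac{m_4}2+m_2=\frac{107}{40}-\frac{17}{32}r-\frac3{16}r^2 .
$$
Next choose $P=6-v^2$. By \eqref{fB},
\begin{align*}
\tfrac12P^TBP&=\frac{161}5-\frac r2\Big(36-12\Big(m_2+\frac1{12}\Big)+m_4+\frac{m_2}2+\frac1{80}\Big)\\
&=\frac{161}5-\frac r2\Big(\frac{1961}{80}-\frac{21}{16}r+\frac38r^2\Big).
\end{align*}
Both expressions decrease in $r>0$. At $r=8/3$ the first equals $-3/40$ and the second equals $113/180$. So we may take $\tau_0=4/3$.

Let $n\geq4$ and $D=2$. Choose $P$ with $P(v-D)=v^2(v+3)$, so that $G=\frac17v^7+v^6+\frac95v^5$. Then
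$$
P^TAP=G(3)-m_6<1479-m_6 .
$$
By \eqref{mom}, $m_6$ increases with $\tau$, and at $\tau=1$ we have $m_2=3$, $m_4=45$, $m_6=1743$. In view of (a), any $\tau_0<1$ close to $1$ will do.

\smallskip
\noindent\emph{Step 3.} Consider the rectangle $1/2\leq\tau\leq\tau_1$, $D_0\leq D\leq D_1$. Its boundary consists of four consecutive closed arcs on which, for $\theta=1$,
\begin{align*}
\beta&>0\quad\text{on }\{D=D_0,\ \tau\leq\tau_0\}\cup\{\tau=1/2\},\\
\alpha&>0\quad\text{on }\{D=D_1\},\\
\beta&<0\quad\text{on }\{\tau=\tau_1\},\\
\alpha&<0\quad\text{on }\{D=D_0,\ \tau\geq\tau_0\}.
\end{align*}
These inequalities persist for $\theta$ close to $1$. By the Poincar\'e--Miranda theorem, for each such $\theta$ the functions $\alpha$ and $\beta$ have a common zero in the rectangle.

\smallskip
\noindent\emph{Step 4.} Along a sequence $\theta\uparrow1$, these zeros converge to a common zero with $\theta=1$ and $D\geq D_0$. The rank is lower semicontinuous. So \eqref{goal} holds far enough along the sequence, provided that $\dim\ker B\leq1$ at the limit point. We check this now.

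Let $n=3$. The matrix $-B/2$ is positive semidefinite, with entries $h_{i+j}$ such that
$$
h_0=\tau-1,\qquad h_1=h_3=0,\qquad h_2=\tau(m_2+D^2/3)-1/3 .
$$
Thus $\tau\geq1$ and $h_2>0$, and the first two rows are independent.

Let $n\geq4$, so that $D\geq2$. We have $B=\int e\otimes e\;\omega\,dv$ with
$$
\omega(v)=\mathbf 1_{\{|v|<1\}}-r\,\nu\big((v-D,v+D)\big).
$$
For $|v|<1$ the inequality $|DW+s_N-v|<D$ means that $W\in\{0,-s_N\}$. Hence $\omega$ is constant on $(-1,1)$. Outside this interval, $\omega$ is nonpositive and not a.e.\ zero. The constant is therefore positive, since otherwise $\beta<0$. If $\dim\ker B\geq2$, the kernel contains a nonzero polynomial $(1-v)Q$. Pairing it with $(1+v)Q$ gives $\int(1-v^2)Q^2\omega\,dv=0$. This is impossible, because $(1-v^2)\omega$ is nonnegative everywhere and positive on $(-1,1)$. \hfill$\Box$

\section{The general case; proof of the main theorem}

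We return to the curve $M$ and prove our main result.

\begin{theorem}\label{main}
Let $d\geq2$ and let $f\in C^\infty(I;\R^d)$ be non-degenerate. For any $\eta_1,\dots,\eta_d\in C^\infty(I)$, the system \eqref{law}, \eqref{ent} has an oscillating solution in the sense of Definition \ref{osc}.
\end{theorem}

First we transfer the laminate of Theorem \ref{model} to $M$. Below, $w$ ranges over the finite words in the letters $+$ and $-$, including the empty word, and $|w|$ is the length of $w$.

\begin{proposition}\label{tree}
There are a number $\eps_1<1$, uniformly bounded open subsets $\cO_w$ of $\V$, points $Z_w\in\cO_w$, and continuous maps $\Phi_w:\cO_{w+}\times\cO_{w-}\to\V$ with the following properties.
\begin{itemize}
\item[(i)] $Z_w=\Phi_w(Z_{w+},Z_{w-})$.
\item[(ii)] Every value $\Phi_w(Y^+,Y^-)$ is the midpoint of a singular segment with endpoints $(1-s)M(v^\pm)+sY^\pm$. Here $0<s\leq\eps_1$, $v^\pm$ is a root of $Y^\pm$, and $v^+\neq v^-$.
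\item[(iii)] On each $\cO_w$ there are smooth functions $z_1,z_2,z_3$ such that $z_i(Y)$ is a root of $Y$. For $i\neq j$, the function $\gamma_{ij}=dz_j\big(M(z_i)-Y\big)$ does not vanish and has the sign of $i-j$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $\eps,\theta,D,\nu$ from Theorem \ref{model}, and put $Z=H(\nu)$. Let $\cO$ be a small open ball about $Z$ in $\R^{n\times n}$, and let $(c,\ell)$ be close to $(c_0,0)$.

\smallskip
\noindent\emph{Step 1.} Given $Y^\pm\in\cO$, put $\tilde Y^\pm=T^{\pm D}_{c,\ell}(Y^\pm)$. By \eqref{T0}, this matrix is close to $H(\nu_\pm)$. By Theorem \ref{model}(i), the function $z\mapsto\det(M_{c,\ell}(z)-\tilde Y^\pm)$ has a simple zero $z^\pm$ near $\mp1$. By Theorem \ref{model}(ii), there is a unique $s$ near $\eps$ for which the two matrices
$$
(1-s)M_{c,\ell}(z^\pm)+s\tilde Y^\pm
$$
have a singular difference. We may assume that $0<s\leq\eps_1:=(1+\eps)/2$. Denote the midpoint of the two matrices by $\Phi(c,\ell,Y^+,Y^-)$. By the implicit function theorem, $\Phi$ is smooth. At $\ell=0$ it does not depend on $c$, and \eqref{self} gives $\Phi(c,0,Z,Z)=Z$.

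Let $z_1<z_2<z_3$ be three of the zeros which Lemma \ref{roots} provides for $\mu=\nu$, with kernel polynomials $P_j$. They extend to simple zeros of $z\mapsto\det(M_{c,\ell}(z)-Y)$, smooth in $(c,\ell,Y)$. At $\ell=0$ and $Y=Z$, the cofactor matrix at $z_j$ is a nonzero multiple of $P_j\otimes P_j$. So formula \eqref{dz}, written for $H$, gives
$$
dz_j\big(H(z_i)-Z\big)=P_j^T\big(H(z_i)-H(z_j)\big)P_j=\int_{z_j}^{z_i}P_j^2 .
$$
This number has the sign of $i-j$. The signs persist for $Y\in\cO$ and $(c,\ell)$ near $(c_0,0)$.

\smallskip
\noindent\emph{Step 2.} For a function $Y=Y(c,\ell)$, set
$$
\mathcal F(Y)(c,\ell)=\Phi\big(c,\ell,Y(c+D\ell,\theta\ell),Y(c-D\ell,\theta\ell)\big).
$$
As in Sternberg's work on contractions \cite{Ste}, we first solve $\mathcal F(Y)=Y$ to high order. We claim that for every $k\geq0$ there is
$$
Y^{(k)}=Z+\sum_{j=1}^k\ell^jp_j(c,\log\ell)\quad\text{with}\quad\mathcal F(Y^{(k)})-Y^{(k)}=O(\ell^{k+1/2}),
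$$
uniformly for $c$ near $c_0$. Here $p_j$ is a matrix-valued polynomial in its second variable, with coefficients smooth in $c$.

The case $k=0$ is clear. Given $Y^{(k-1)}$, Taylor's formula expands $\mathcal F(Y^{(k-1)})-Y^{(k-1)}$ in terms of the same form, up to $O(\ell^{k+1/2})$. By the induction hypothesis, only a term $\ell^k\rho(c,\log\ell)$ can be present. Adding $\ell^kp(c,\log\ell)$ to $Y^{(k-1)}$ replaces $\rho$ by
$$
\rho-({\rm Id}-\theta^kLS)p .
$$
Here $S$ is the shift of the second variable by $\log\theta$, and $L=(\pa_{Y^+}+\pa_{Y^-})\Phi(c,0,Z,Z)$ is a constant linear map.

The operator ${\rm Id}-\theta^kLS$ is onto on polynomials. Indeed, its product with its adjugate is the scalar operator $\Pi(S)$, where $\Pi(\zeta)=\det({\rm Id}-\theta^k\zeta L)$ is a nonzero polynomial. Write $\Pi(\zeta)=(\zeta-1)^m\Pi_1(\zeta)$ with $\Pi_1(1)\neq0$. The difference operator $S-1$ is onto, and $\Pi_1(S)$ is triangular and invertible. Applying a fixed linear right inverse to $\rho(c,\cdot)$, we obtain $p_k$, and the claim follows.

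\smallskip
\noindent\emph{Step 3.} Let $C_0$ be a Lipschitz constant of $\Phi$ in $(Y^+,Y^-)$, for the maximum of the two norms. Fix $k\geq1$ with $C_0\theta^k\leq1/2$. For small $\ell_0>0$, put
$$
\ell_w=\theta^{|w|}\ell_0,\qquad c_\emptyset=c_0,\qquad c_{w\pm}=c_w\pm D\ell_w .
$$
Then $|c_w-c_0|\leq D\ell_0/(1-\theta)$. Consider the complete metric space of families $(Y_w)$ with
$$
\sup_w\ell_w^{-k}\,\big|Y_w-Y^{(k)}(c_w,\ell_w)\big|\leq1,
$$
with the corresponding weighted supremum distance. If $\ell_0$ is small, all such $Y_w$ lie in $\cO$. The map
$$
(Y_w)\mapsto\big(\Phi(c_w,\ell_w,Y_{w+},Y_{w-})\big)
$$
is $\frac12$-Lipschitz, and it moves the center of the space by $O(\ell_0^{1/2})$. For small $\ell_0$ it therefore has a fixed point $(Y_w)$.

Write $\Lambda_w=\Lambda_{c_w,\ell_w}$, and define
$$
Z_w=\Lambda_w^{-1}(Y_w),\qquad\cO_w=\V\cap\Lambda_w^{-1}(\cO),
$$
$$
\Phi_w(Y^+,Y^-)=\Lambda_w^{-1}\Phi\big(c_w,\ell_w,\Lambda_{w+}(Y^+),\Lambda_{w-}(Y^-)\big).
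$$
The sets $\Lambda_w^{-1}(\cO)$ are uniformly bounded. Each zero $z$ from Step 1 gives a root $c_w+\ell_wz$, which lies in $J$ if $\ell_0$ is small. This yields (i)--(iii), once we know that $Z_w\in\V$. To see this, iterate the relation $Z_w=\Phi_w(Z_{w+},Z_{w-})$ a number $g$ of times. It expresses $Z_w$ as a convex combination of points of $K$ and of uniformly bounded matrices with total weight at most $\eps_1^g$. Hence $Z_w$ lies in the convex hull of $K$, which is contained in $\V$.
\end{proof}

Proposition \ref{baire} requires an open set. We produce it with the vector fields
$$
F_i(Y)=M(z_i(Y))-Y,\qquad Y\in\cO_w,\quad i=1,2,3.
$$
By \eqref{dz1}, $z_i$ is constant along $F_i$. Thus the local flow of $F_i$ is
$$
\psi_i^t(Y)=e^{-t}Y+(1-e^{-t})M(z_i(Y)),
$$
a motion towards $K$ along a singular segment.

\begin{lemma}\label{access}
Let $k=\dim\V$, $Y\in\cO_w$ and $\delta>0$. There are indices $i_1,\dots,i_k$ and a point $\mathbf t\in(0,\delta)^k$ at which
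$$
\Psi(Y,\mathbf t)=\psi_{i_k}^{t_k}\circ\dots\circ\psi_{i_1}^{t_1}(Y)
$$
is defined and $\pa_{\mathbf t}\Psi(Y,\mathbf t):\R^k\to\V$ is invertible.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the module over $C^\infty(\cO_w)$ generated by the $F_i$ and their iterated Lie brackets. It is closed under brackets. We have
$$
[F_i,F_j]=\gamma_{ij}M'(z_j)-\gamma_{ji}M'(z_i)-F_i+F_j .
$$
Take $(i,j)=(1,2),(2,3),(3,1)$. The coefficients of $M'(z_1),M'(z_2),M'(z_3)$ form a matrix with determinant
$$
\gamma_{12}\gamma_{23}\gamma_{31}-\gamma_{21}\gamma_{32}\gamma_{13},
$$
which is positive by Proposition \ref{tree}(iii). Hence $M'(z_i)\in\mathcal L$ for $i=1,2,3$. Next,
$$
[F_2,M^{(m)}(z_1)]=\gamma_{21}M^{(m+1)}(z_1)-dz_2\big(M^{(m)}(z_1)\big)M'(z_2)+M^{(m)}(z_1).
$$
By induction, $M^{(m)}(z_1)\in\mathcal L$ for all $m\geq1$. By (H2), $\mathcal L$ spans $\V$ at every point.

We conclude by the argument of \cite{Kre}. Suppose that a composition of $j<k$ flows, starting at $Y$, is an immersion at some point of $(0,\delta)^j$. Near that point it parametrizes a $j$-dimensional submanifold, which is $\{Y\}$ if $j=0$. If all the $F_i$ were everywhere tangent to this submanifold, all fields in $\mathcal L$ would be tangent as well, which is impossible. So some $F_i$ is not tangent at some point. Appending its flow for a small positive time gives an immersion of $j+1$ variables.
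\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}

\smallskip
\noindent\emph{Step 1.} We construct points $\hat Z_w\in\cO_w$, compositions of flows $\Psi_w$ in $\cO_w$, and positive times $\mathbf t_w$ such that
\begin{equation}\label{hat}
\hat Z_w=\Psi_w\big(\Phi_w(\hat Z_{w+},\hat Z_{w-}),\mathbf t_w\big),
\end{equation}
with $\pa_{\mathbf t}\Psi_w$ invertible at this argument.

At stage $g$ we have a family $(Z^g_w)$ which satisfies \eqref{hat} for $|w|<g$ and equals $(Z_w)$ for $|w|\geq g$. For each $|w|<g$ we have also fixed a closed ball $\mathcal C_w\subset\cO_{w+}\times\cO_{w-}$. It contains $(Z^g_{w+},Z^g_{w-})$ in its interior, and on it the right-hand side of \eqref{hat} is defined, with $\pa_{\mathbf t}\Psi_w$ invertible. We start with $Z^0_w=Z_w$.

For each of the finitely many words of length $g$, choose $\Psi_w$ and $\mathbf t_w$ by Lemma \ref{access} with $Y=Z_w$. Then fix a small ball $\mathcal C_w$ about $(Z_{w+},Z_{w-})$, and put $Z_w^{g+1}=\Psi_w(Z_w,\mathbf t_w)$. Recompute the points with shorter words from \eqref{hat}. If $\delta$ in the lemma is small enough, continuity shows that every point moves by less than $2^{-g}$ and that all pairs stay in the interiors of their balls. The limits $\hat Z_w=\lim_gZ^g_w$ have the required properties.

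By \eqref{hat} and Proposition \ref{tree}(ii), $\hat Z_w$ is a convex combination of points of $K$ and of $\hat Z_{w\pm}$. The latter have total weight at most $\eps_1$, and two distinct points $M(v^\pm)$ have positive weight. By iteration,
\begin{equation}\label{mu}
\hat Z_w=\int M\,d\mu_w,
\end{equation}
where $\mu_w$ is a probability measure on $\bar J$ which is not a Dirac mass.

\smallskip
\noindent\emph{Step 2.} Let $U$ be the smallest subset of $\V$ which contains all the $\hat Z_w$ and obeys the following two rules.
\begin{itemize}
\item[(R1)] If $Y\in U$ and $z$ is a root of $Y$, then $(1-s)Y+sM(z)\in U$ for $0\leq s<1$.
\item[(R2)] A singular segment with endpoints in $U$ is contained in $U$.
\end{itemize}
By \eqref{mu}, $U$ lies in the convex hull of $K$, and so it is bounded.

We claim that $U$ is open. By Proposition \ref{tree}(ii) and the two rules, $\Phi_w(\hat Z_{w+},\hat Z_{w-})\in U$. By (R1), the images of this point under $\Psi_w(\cdot,\mathbf t)$, with $\mathbf t$ near $\mathbf t_w$, lie in $U$. They fill a neighborhood of $\hat Z_w$. Thus the interior of $U$ contains all the $\hat Z_w$.

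The interior obeys (R2), because translates of singular segments are singular. It also obeys (R1). Indeed, the map $Y\mapsto(1-s)Y+sM(z(Y))$ has the differential
$$
C\mapsto(1-s)C+s\,dz(C)M'(z).
$$
By \eqref{dz1} its eigenvalues are $1-s$ and $1$, so the map is locally open. By minimality, $U$ coincides with its interior.

\smallskip
\noindent\emph{Step 3.} We show that $\Theta_U\equiv0$. Let $z$ be a root of $Y\in U$, and let $0\le s<s'<1$. The segment from $Y$ to $(1-s')Y+s'M(z)$ is singular and lies in $U$. Use the convexity of $\Theta_U$ on it, together with $\Theta_U\leq\dist(\cdot,K)$, and let $s'\to1$. We get
\begin{equation}\label{theta}
\Theta_U\big((1-s)Y+sM(z)\big)\leq(1-s)\Theta_U(Y).
\end{equation}
Combined with \eqref{hat} and Proposition \ref{tree}(ii), this gives
$$
\Theta_U(\hat Z_w)\leq\frac{\eps_1}2\big(\Theta_U(\hat Z_{w+})+\Theta_U(\hat Z_{w-})\big).
$$
Since $\Theta_U$ is bounded and $\eps_1<1$, it vanishes at every $\hat Z_w$. The set $\{Y\in U:\Theta_U(Y)=0\}$ obeys (R1) by \eqref{theta}, and (R2) by convexity. Hence it is all of $U$.

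\smallskip
\noindent\emph{Step 4.} Apply Proposition \ref{baire} with $\bar Y=\hat Z_\emptyset$. Take any element of $\X$ with values in $K$, and write it as $M(u)$ with $u:\Omega\to\bar J$. Extended by zero, $M(u)-\bar Y$ is divergence-free in $\R^n$, being a weak limit of such fields. Extend $u$ periodically. Summing integer translates, we obtain
$$
\Div M(u)=0,\qquad\Div\big[\mathbf 1_{\{t>0\}}(M(u)-\bar Y)\big]=0\qquad\text{in }\mathcal D'(\R^n).
$$
The first identity gives \eqref{law} and \eqref{ent}. The second shows that, for every smooth $\Z^d$-periodic function $\phi$, every $i$ and a.e.\ $t>0$,
\begin{equation}\label{tr}
\Big|\int_{(0,1)^d}\big(M_{i0}(u(t,x))-\bar Y_{i0}\big)\phi(x)\,dx\Big|\leq Ct\,\|\nabla\phi\|_\infty .
\end{equation}
Let $E$ be a set of full measure on which \eqref{tr} holds for all trigonometric monomials.

Put $\bar u=\int v\,d\mu_\emptyset(v)$. The case $i=0$ gives $u(t,\cdot)\rightharpoonup\bar u$ as $t\to0$, $t\in E$. Now take $\phi=1$ and the index $i$ from (H3). By \eqref{mu} and the strict Jensen inequality,
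$$
\int_{(0,1)^d}M_{i0}(u(t,x))\,dx=\int M_{i0}\,d\mu_\emptyset\neq M_{i0}(\bar u),\qquad t\in E.
$$
Since $M_{i0}$ is Lipschitz on $\bar J$, the integral $\int_{(0,1)^d}|u(t,x)-\bar u|\,dx$ is bounded below on $E$ by a positive constant. \hfill$\Box$

\begin{remark}
The interval $I$ may be replaced by any subinterval, so the solution can be taken uniformly as close as we wish to any constant in $I$.
\end{remark}

\section{Consequences for compensated compactness}

The one-dimensional theorem has two conclusions: weak limits are solutions, and the convergence is strong. Both fail for $d\geq2$, even when the entropy productions vanish identically.

\begin{theorem}\label{cc}
Under the assumptions of Theorem \ref{main}, there is a sequence of solutions of \eqref{law}, \eqref{ent}, with values in a fixed compact subset of $I$, which converges weakly-$\star$ to a smooth function that does not solve \eqref{law}. No subsequence converges in $L^1_{\rm loc}$.
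\end{theorem}

\begin{proof}
We keep the notation of the previous proof. By Step 4, $\X$ contains a field whose entry $Y_{00}$ is not constant. Hence so does $\X_0$. Call such a field $Y^*$, and let $u^*$ be the periodic extension of $c_0+Y^*_{00}$. This function is smooth and nonconstant, takes values in $\bar J$, and equals $\bar u$ near $t=0$. By the method of characteristics, it does not solve \eqref{law}.

By Proposition \ref{baire}, $Y^*$ is a weak limit of fields $M(u_j)\in\X$. The periodic extensions of the $u_j$ solve \eqref{law}, \eqref{ent} by Step 4, and they converge weakly-$\star$ to $u^*$. Strong convergence of a subsequence would make $u^*$ a solution.
\end{proof}

\begin{remark}
For $d\geq2$, any compactness or strong trace criterion which assumes only an $L^\infty$ bound, the equation and control of the productions of smooth entropies must therefore use at least $d+1$ entropies. We do not decide whether $d+1$ are enough.
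\end{remark}

\begin{example}
Consider the two-dimensional Burgers equation with the entropies $f_1,f_2$ of \cite{TRB}. The system \eqref{law}, \eqref{ent} reads
\begin{equation}\label{burg}
\pa_t\frac{u^{k}}{k}+\pa_{x_1}\frac{u^{k+1}}{k+1}+\pa_{x_2}\frac{u^{k+2}}{k+2}=0,\qquad k=1,2,3 .
\end{equation}
By Theorem \ref{cc}, it has a uniformly bounded sequence of solutions which is not precompact in $L^1_{\rm loc}$. Hence the bound on the time derivatives cannot be dropped from the theorem of \cite{TRB}.

Now rename $t$ in \eqref{burg} as a third space variable. The same functions become stationary solutions of the three-dimensional conservation law with flux $g(u)=(u,u^2/2,u^3/3)$. For $\xi\neq0$ the function $\xi\cdot g'$ has at most two zeros, so $g$ satisfies the three-dimensional form of the nonlinearity condition of \cite{TRB}. The time derivatives vanish, and so do the productions of the three entropies $g_1,g_2,g_3$. Yet the sequence is not precompact. Thus, even with time regularity, the theorem does not extend to three space dimensions.
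\end{example}

\end{document}
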